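\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\i}{\mathbf i}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lim}{Lim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Gaussian asymptotics of lattice log--gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

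\begin{document}

\begin{abstract}
We study the general--$\beta$ log--gas restricted to the roots of unity, a discretization with no known integrable structure. We prove that its linear statistics are asymptotically Gaussian, with the covariance of random matrix theory, whenever the density is irrational, or equals $p/q$ and $\beta<2q^2$. This is the entire liquid phase predicted in the physics literature. The result holds on all polynomial mesoscopic scales for an arbitrary smooth potential, and on the global scale in the absence of a potential. It is stable under convex short--range perturbations of the interaction.

The proof derives loop equations for a gas of fractional charges hidden in the model, and combines them with correlation inequalities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Continuous log--gases}

The circular $\beta$--ensemble is the law of $N$ angles with density proportional to $\prod_{i<j}|e^{\i\theta_i}-e^{\i\theta_j}|^\beta$. For a smooth real function $f$, the centered sum $\sum_i f(\theta_i)$ converges without normalization to a Gaussian variable of variance $\frac2\beta\|f\|^2$, where
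\[
 \|f\|^2=\sum_{k\in\Z}|k|\,|\hat f_k|^2,\qquad \hat f_k=\frac1{2\pi}\int_{-\pi}^{\pi} f(\theta)e^{-\i k\theta}d\theta ,
\]
see \cite{JM}. Gaussian fluctuations with a universal covariance persist for general potentials \cite{J} and on mesoscopic scales \cite{BL,La}. Most proofs rest on loop equations, which come from integration by parts.

\subsection{Two discretizations}

Integration by parts is not available on a lattice. Borodin, Gorin and Guionnet \cite{BGG} overcame this by changing the model. They replaced the power $\beta$ by a ratio of Gamma functions, and the lattice by a shifted one. The resulting ensembles satisfy Nekrasov's equations, and their global fluctuations are the same as in the continuum. This theory has since been developed much further \cite{GH,BoGG}. It does not apply to what \cite{BGG} calls the naive discretization, in which one keeps the interaction and confines the particles to a lattice. One would like to know whether the lattice is invisible only because of integrability.

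We consider the naive model. Let $\theta_x=2\pi x/M$ for $x\in\Z_M$, and let $|x|$ be the distance from $x$ to $0$ in $\Z_M$. The \emph{lattice log--gas} is the measure on $N$--point subsets of $\Z_M$ given by
\begin{equation}\label{eq_model}
 \Pp(x_1,\dots,x_N)=\frac1Z\prod_{i<j}\bigl|e^{\i\theta_{x_i}}-e^{\i\theta_{x_j}}\bigr|^\beta e^{-u(|x_i-x_j|)}\prod_{i=1}^N e^{-MW(\theta_{x_i})}.
\end{equation}
Here $\beta>0$, the potential $W$ is a smooth function on the circle, and $u$ is a convex function on $\{1,2,\dots\}$ with finite support. The main case is $u=0$.

For $u=W=0$, Gaudin \cite{Gau} solved the model at $\beta=1,2,4$. A conductor--insulator transition for log--gases in a periodic background was predicted by Forrester \cite{Fo}. Renormalization group arguments and simulations of Narayan and Shastry \cite{NS}, and of St\'ephan, Misguich and Pasquier \cite{SMP}, lead to the following prediction: at density $p/q$ the gas is a Gaussian liquid for $\beta<2q^2$ and a crystal for $\beta>2q^2$. The heuristic reason is the energy--entropy balance of Thouless \cite{Th}. Defects of the crystal carry charge $\pm1/q$. Two opposite defects at distance $R$ cost energy $\beta q^{-2}\ln R$ and gain entropy $2\ln R$. We are not aware of a published central limit theorem for \eqref{eq_model} outside the exactly solvable cases.

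\subsection{Global and mesoscopic fluctuations}

Call $\rho\in(0,1)$ \emph{subcritical} if it is irrational, or if $\rho=p/q$ in lowest terms and $\beta<2q^2$. For each $\beta$, all but finitely many densities are subcritical.

\begin{theorem}\label{Theorem_global}
Let $W=0$, and let $N/M$ converge to a subcritical density as $M\to\infty$. For every real $C^1$ function $f$ on the circle, $\sum_i f(\theta_{x_i})-\E\sum_i f(\theta_{x_i})$ converges, in distribution and in moments, to a centered Gaussian variable of variance $\frac2\beta\|f\|^2$.
\end{theorem}

For general $W$, the \emph{equilibrium density} $\varrho_M$ minimizes
\[
 \frac\beta2\iint\ln\frac1{|e^{\i\theta}-e^{\i\theta'}|}\,\varrho(\theta)\varrho(\theta')\frac{d\theta\, d\theta'}{4\pi^2}+\int W\varrho\,\frac{d\theta}{2\pi}
\]
among functions $0\le\varrho\le1$ with mean $N/M$. It may have any number of bands, voids and saturated regions. Label the sites by the integers in $(-M/2,M/2]$.

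\begin{theorem}\label{Theorem_meso}
Suppose that $\varrho_M(\theta)$ converges to a subcritical density as $M\to\infty$ and $\theta\to0$. Let $M^\gamma\le R=o(M)$ for some $\gamma>0$. For every compactly supported real $C^1$ function $g$, the centered sum $\sum_i g(x_i/R)$ converges, in distribution and in moments, to a centered Gaussian variable of variance
\[
 \frac1{2\beta\pi^2}\iint_{\R^2}\left(\frac{g(x)-g(y)}{x-y}\right)^2dx\,dy .
\]
\end{theorem}

The potential may depend on $M$ if its derivatives are bounded uniformly, so the choice of the point $\theta=0$ is no restriction.

\begin{corollary}\label{Corollary_number}
In the setting of Theorem \ref{Theorem_global}, let $\mathcal N_l$ be the number of particles in $l$ consecutive sites. If $M^\gamma\le R\le M/2$, then
\[
 \frac1R\sum_{l=1}^R\Var\mathcal N_l=\left(\frac2{\beta\pi^2}+o(1)\right)\ln R .
\]
\end{corollary}

\begin{remark}
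These results cover the liquid side of the predicted phase diagram, up to the predicted critical point. We do not prove crystallization for $\beta>2q^2$, and we say nothing about $\beta=2q^2$. We treat the global scale only for $W=0$.
\end{remark}

\subsection{Method}

We prove matching lower and upper bounds on the variance, under every exponential tilt.

For the lower bound, we freeze most of the configuration and leave only the lengths of some short periodic patterns free. Changing such a length creates a fractional charge. The conditional law of these charges is, up to a negligible error, a mixture of shifted \emph{discrete Gaussian chains} with inverse--square interaction. An inequality of Regev and Stephens-Davidowitz \cite{RS} removes the shifts. The use of this inequality on mixtures of Gaussians goes back to \cite{AHPS}; see also \cite{CDL}.

The discrete Gaussian chain was studied in \cite{KH,FZ}. Garban \cite{Ga} proved that it has the scaling limit of the real--valued chain at sufficiently high temperature. We need this up to the critical point predicted by Schmid \cite{Sc}; see \cite{PBM} for recent numerics. We show by monotonicity that a suitable limit is covariant under diffeomorphisms of the circle, which yields loop equations. They have a unique solution when the total charge is one, in analogy with the classification of conformal boundary states \cite{GR}. We pass to total charge zero by a truncation argument borrowed from Gaussian multiplicative chaos \cite{Be}.

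The upper bound comes from the FKG inequality. We show that the limiting covariance is at most that of random matrix theory as soon as the sum of the angles is asymptotically uniform and independent of the linear statistics.

\subsection{Organization of the paper}

Section \ref{Section_upper} contains the upper bound. Section \ref{Section_chain} treats the discrete Gaussian chain, and Section \ref{Section_reduction} reduces the lattice gas to it. The main results are deduced in Section \ref{Section_proofs}.

\section{Monotonicity and the upper bound}\label{Section_upper}

For $0<\eps\le1$, let $\Phi=\Phi_\eps$ be the increasing diffeomorphism of $\R$ with $\Phi(0)=0$ and $\tan(\Phi(\theta)/2)=\eps^{-1}\tan(\theta/2)$. It is a M\"obius transformation of the circle which magnifies the scale $\eps$. In particular,
\begin{equation}\label{eq_Mobius}
 \frac{\Phi'(\theta)\Phi'(\theta')}{\sin^2\frac{\Phi(\theta)-\Phi(\theta')}2}=\frac1{\sin^2\frac{\theta-\theta'}2},\qquad
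 \eps^{-1}\cos^2\frac{\Phi(\theta)}2\le\Phi'(\theta)\le\eps^{-1}.
\end{equation}
Set $\vartheta_i=\Phi(\theta_{x_i})$ and, for a periodic function $f$,
\[
 X(f)=\sum_i f(\vartheta_i)-\E\sum_i f(\vartheta_i).
\]
In this section $N$, $W$ and $\eps$ are arbitrary, and $M$ exceeds twice the range of $u$.

\subsection{Labeled configurations}

Let $\mathcal X=\{x\in\Z^N:x_1<\dots<x_N<x_1+M\}$. This is a sublattice of $\Z^N$ for the coordinatewise order. The configurations of the gas are the orbits of the relabeling $(x_1,\dots,x_N)\mapsto(x_2,\dots,x_N,x_1+M)$. Relabeling increases $Y=\sum_i\vartheta_i$ by $2\pi$.

For a trigonometric polynomial $a$, put $y(a)=\hat a_0Y+X(a^\flat)$, where $a^\flat$ is a periodic primitive of $a-\hat a_0$. If $a\ge0$, then $y(a)$ is an increasing function on $\mathcal X$. Write $y_k=y(e^{\i k\theta})$.

\begin{lemma}\label{Lemma_FKG}
Let $\cJ=\sum\cJ_ke^{\i k\theta}$ be a real even trigonometric polynomial with $\cJ(\theta)\le\beta/(4\sin^2(\theta/2))$. For any real function $w$, the weight
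\[
 \Pp(x)\exp\Bigl(-\frac12\sum_k\cJ_k|y_k|^2+\sum_iw(x_i)\Bigr)
\]
is log--supermodular on $\mathcal X$.
\end{lemma}

\begin{proof}
Up to one--body terms, the logarithm of the weight is the sum over $i<j$ of
\[
 \beta\ln\sin\frac{\theta_{x_j}-\theta_{x_i}}2-\cJ_0\vartheta_i\vartheta_j-\sum_{k\ne0}\frac{\cJ_k}{k^2}e^{\i k(\vartheta_i-\vartheta_j)}-u(|x_j-x_i|).
\]
The last term is a concave function of $x_j-x_i\in\{1,\dots,M-1\}$, hence supermodular. By \eqref{eq_Mobius}, the mixed derivative of the other terms in $\vartheta_i,\vartheta_j$ is $\beta/(4\sin^2\frac{\vartheta_i-\vartheta_j}2)-\cJ(\vartheta_i-\vartheta_j)\ge0$.
\end{proof}

By the FKG inequality \cite{FKG}, increasing functions are nonnegatively correlated under a log--supermodular probability measure. In particular, multiplying the weight by an increasing function raises the expectations of increasing functions.

\begin{proposition}\label{Prop_subgaussian}
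If $f$ has Lipschitz constant $\kappa$, then $\E e^{X(f)}\le\exp(C(\kappa+\kappa^2))$, where $C$ depends only on $\beta$.
\end{proposition}

\begin{proof}
Let $c=\beta/4$, write $X=X(f)$, and let $\Pp_s^t$ be the probability measure on $\mathcal X$ proportional to $\Pp(x)\exp(-c(Y-s)^2/2+tX)$. It is log--supermodular by Lemma \ref{Lemma_FKG} with $\cJ=c$. The measure $\Pp$ is a mixture of the projections of $\Pp^0_s$, $0\le s<2\pi$. Moreover, $\Pp^0_{s+2\pi}$ is the image of $\Pp^0_s$ under relabeling.

Let $b$ be the smallest positive multiple of $2\pi$ with $cb\ge\kappa$. The functions $\kappa Y\pm X$ are increasing. Hence for $|t|\le1$ the measure $\Pp_s^t$ lies stochastically between $\Pp^0_{s-b}$ and $\Pp^0_{s+b}$. Therefore
\[
 \E_s^t(\kappa Y+X)\le\E^0_s(\kappa Y+X)+\kappa b,\qquad \E_s^tY\ge\E^0_sY-b,
\]
and so $\E_s^tX\le\E^0_sX+2\kappa b$. In the same way, $\E^0_{s'}X\le\E^0_sX+4\pi\kappa$ for $|s-s'|\le2\pi$. Since $\E X=0$, we get $\E_s^0X\le4\pi\kappa$. It remains to use $\ln\E^0_se^X=\int_0^1\E_s^tX\,dt$.
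\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{Prop_upper}
Suppose that along a sequence $M\to\infty$ the variables $X(f)$, indexed by real trigonometric polynomials, converge jointly in law. Suppose also that
\begin{equation}\label{eq_uniform}
 \E\exp\bigl(\i PY+\i X(f)\bigr)\to0\qquad\text{for all such $f$ and all }P\in\Z\setminus\{0\}.
\end{equation}
Then $\Lambda(f)=\lim\ln\E e^{X(f)}$ satisfies $\frac{d^2}{dt^2}\Lambda(tf)\le\frac2\beta\|f\|^2$ for all real $t$.
\end{proposition}

\begin{proof}
Fix a large integer $R$, put $p_j=(R-|j|)_+/R^2$, and let
\[
 \cJ(\theta)=\beta\,\frac{1-\sum_jp_j\cos j\theta}{4\sin^2(\theta/2)},\qquad\text{so that}\qquad\cJ_k=\frac\beta2\sum_jp_j(|j|-|k|)_+ .
\]
The Fej\'er kernel is nonnegative, so Lemma \ref{Lemma_FKG} applies. We have $\cJ_k>0$ exactly for $|k|\le R-2$. Let $\mathcal V$ be the space of real trigonometric polynomials of mean zero and degree at most $R-2$, with the scalar product of $L^2(d\theta/2\pi)$. We let $\cJ$ act on $\mathcal V$ by convolution.

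For $\xi\in\mathcal V$, consider the probability measure on $\mathcal X$ proportional to $\Pp(x)\exp(-\frac12\sum\cJ_k|y_k|^2+y(\xi))$. Summing over labelings means summing $y_0$ over $Y+2\pi\Z$. By \eqref{eq_uniform}, $Y$ modulo $2\pi$ is asymptotically uniform and independent of the other $y_k$. Hence our measure has a limit, in which $y_0$ is Gaussian with variance $1/\cJ_0$ and is independent of the other $y_k$. The latter have their original limit law, reweighted by $\exp(-\frac12\sum_{k\ne0}\cJ_k|y_k|^2+y(\xi))$. Moments converge by Proposition \ref{Prop_subgaussian}. Let $\exp\Lambda_1(\xi)$ be the normalizing constant of this reweighting.

Let $\phi$ be a Fej\'er kernel of mean one. In the limit measure, the kernel
\[
 \Cov\bigl(y(\phi(\theta-\cdot)),\,y(\phi(\theta'-\cdot))\bigr)
\]
is nonnegative by FKG. Its mean over $\theta'$ is $\Cov(y(\phi(\theta-\cdot)),y_0)=1/\cJ_0$. Schur's test gives $\Var y(\phi*a)\le\langle a,a\rangle/\cJ_0$. Letting the order of $\phi$ tend to infinity, we find that the Hessian of $\Lambda_1$ is at most $1/\cJ_0$ everywhere on $\mathcal V$.

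For $a\in\mathcal V$, a Gaussian integral undoes the reweighting:
\[
 e^{\Lambda(a^\flat)}=\mathrm{const}\int_{\mathcal V}\exp\Bigl(\Lambda_1(a+\zeta)-\tfrac12\langle\zeta,\cJ^{-1}\zeta\rangle\Bigr)d\zeta .
\]
Since $(a+\zeta)^2/(v+v')\le a^2/v+\zeta^2/v'$ for $v,v'>0$, the exponent minus $\frac12\langle a,(\cJ_0-\cJ)^{-1}a\rangle$ is concave in $(a,\zeta)$. Marginals of log--concave functions are log--concave \cite{Pr}. Thus the Hessian of $a\mapsto\Lambda(a^\flat)$ is at most $(\cJ_0-\cJ)^{-1}$. Finally, take $a=f'$ and note that $\cJ_0-\cJ_k\to\beta|k|/2$ as $R\to\infty$.
\end{proof}

\section{The discrete Gaussian chain}\label{Section_chain}

Let $t_j=2\pi j/n$, $j\in\Z_n$. For $d\in\R^n$ with zero sum, put
\begin{equation}\label{eq_A}
 \hat d_k=\sum_jd_je^{\i kt_j},\qquad\cE_n(d)=\sum_{k\in\Z_n\setminus\{0\}}\frac{|\hat d_k|^2}{2|k|},\qquad A(d)=\alpha\cE_n(d)+K\sum_jd_j^2 .
\end{equation}
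Given $\lambda>0$, define the arc $I=\Phi^{-1}([-\pi+\lambda,\pi-\lambda])$. Let $\mathcal L$ be the lattice of those $d\in\Z^n$ with zero sum which vanish when $t_j\notin I$. For a real function $h$ on $(-\pi,\pi)$, let $\chi_n(h)$ be the expectation of $\exp(\i\sum_jd_jh(\Phi(t_j)))$ under the probability measure on $\mathcal L$ proportional to $e^{-A(d)}$.

\begin{theorem}\label{Theorem_chain}
Let $0<\alpha<1$ and $0<\gamma\le1$. Suppose that $n\to\infty$ and
\[
 n^{\gamma-1}\le\eps\le1,\qquad(\ln n)^{-2}\le\lambda\to0,\qquad1\le K\le\tfrac1{16}\gamma(1-\alpha)\ln n .
\]
Let $h(\vartheta)=p\vartheta+h_0(\vartheta)$ with $p\in\R$ and $h_0$ smooth and periodic. Let $h_n-h$ be periodic, with Lipschitz constant tending to zero. If $p=0$, then $\limsup\chi_n(h_n)\le\exp(-\|h_0\|^2/2\alpha)$. If $p\ne0$, then $\chi_n(h_n)\to0$.
\end{theorem}

\subsection{Gaussian measures on lattices}

The following facts are contained in \cite{RS}, or follow by its method.

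\begin{lemma}\label{Lemma_lattice}
Let $Q$ be a positive definite quadratic form on the span of a lattice. Set $Z(a)=\sum_ze^{-Q(z)+\langle a,z\rangle}$, summing over the lattice, and $\chi(b)=Z(\i b)/Z(0)$. For real $a,b,b'$:
\begin{enumerate}
\item $|Z(a+\i b)|\le\chi(b)Z(a)$;
\item $\chi(b)^2\chi(b')^2\le\chi(b-b')$;
\item $\chi(b)$ does not decrease if $Q$ is increased, or if linear constraints are imposed on $z$;
\item with $Q^*(a)=\sup_x(\langle a,x\rangle-Q(x))$, the supremum being over the span, $t\mapsto e^{-t^2Q^*(a)}Z(ta)/Z(0)$ is a characteristic function. In particular, $Z(a)\le e^{Q^*(a)}Z(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a class $c$ of the lattice modulo $2$, let $T_c(a)=\sum_{s\in c}e^{(\langle a,s\rangle-Q(s))/2}$. This function is even, and real for imaginary $a$. The substitution $(z,z')\mapsto(z+z',z-z')$ gives $Z(a)Z(a')=\sum_cT_c(a+a')T_c(a-a')$ for complex $a,a'$. Hence
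\[
 Z(a+\i b)Z(0)=\sum_cT_c(a+\i b)^2,\qquad Z(a)Z(\i b)=\sum_c|T_c(a+\i b)|^2 .
\]
This proves (1), and shows that $\chi\ge0$. The Cauchy--Schwarz inequality gives $\chi(b)^2\chi(b')^2\le\chi(b+b')\chi(b-b')$, whence (2). The same substitution yields
\[
 \Cov\bigl(\cos\langle b,z\rangle,\langle a,z\rangle^2\bigr)=-Z(0)^{-2}\sum_c\Bigl(\sum_{s\in c}e^{-Q(s)/2}\langle a,s\rangle\sin\tfrac{\langle b,s\rangle}2\Bigr)^2\le0 .
\]
So $\chi(b)$ increases with $t$ when $t\langle a,z\rangle^2$ is added to $Q$. This gives (3), constraints being the limit $t\to\infty$. Part (4) is the Poisson summation formula.
\end{proof}

\subsection{A covariant limit}

In Sections 3.2--3.4 we fix a \emph{transcendental} $\alpha\in(0,1)$, let $m\to\infty$ and $\lambda\to0$, and put $K=\frac{1-\alpha}2\ln m$.

A \emph{system} $\cS$ is a finite list of probability measures on the circle with bounded densities, called bumps. To $z\in\Z^\cS$ we associate
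\[
 \mu=\sum_{\nu\in\cS}z_\nu\nu,\qquad\mu_k=\int e^{\i k\theta}d\mu,\qquad\cE(\mu)=\sum_{k\ge1}\frac{|\mu_k|^2}k=-\iint\ln|e^{\i\theta}-e^{\i\theta'}|\,d\mu\,d\mu ,
\]
and $Q(z)=\alpha\cE(\mu)+K\sum z_\nu^2$. Let $\mathbf P$ be the probability measure proportional to $\exp(-Q(z)-\mu_0^2)$. Let $\mathbf P_0$ and $\mathbf P_1$ be its conditional laws given $\mu_0=0$ and $\mu_0=1$. Write $\chi(\cS;h)$ and $\chi_0(\cS;h)$ for the expectations of $\exp(\i\int h\,d\mu)$ under $\mathbf P$ and $\mathbf P_0$. Both are nonincreasing in $\cS$ by Lemma \ref{Lemma_lattice}(3). By Lemma \ref{Lemma_lattice}(4), for periodic $h$,
\begin{equation}\label{eq_domination}
 \mathbf Ee^{\int h\,d\mu}\le e^{\|h\|^2/2\alpha+\hat h_0^2/4},\qquad\mathbf E_0e^{\int h\,d\mu}\le e^{\|h\|^2/2\alpha}.
\end{equation}
So the laws of $\mu$ are tight in the Sobolev space $H^{-2}$. Also $\chi$ and $\chi_0$ are equicontinuous under periodic perturbations of $h$.

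Let $\Gamma$ be the countable group generated by the flows, at rational times, of the vector fields $\cos l\theta$ and $\sin l\theta$, $l\ge0$. Choose finite sets $\{\mathrm{id}\}=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma$ such that every $F\in\Gamma$ satisfies $F\Gamma_t\subset\Gamma_{t+1}$ for all large $t$. Let $\nu_1,\dots,\nu_m$ be the uniform measures on $m$ equal arcs partitioning the circle, and let $O=(\pi-\lambda,\pi+\lambda)$. Define $\cS^{t,s}$ as the list of those bumps $G_*\nu_v$, with $G\in\Gamma_t$ and $1\le v\le m$, whose supports avoid $G'(O)$ for all $G'\in\Gamma_s$. These systems increase in $t$ and decrease in $s$. For $F\in\Gamma$ and large $t,s$,
\begin{equation}\label{eq_sandwich}
 \cS^{t-1,s+1}\subset F_*\cS^{t,s}\subset\cS^{t+1,s-1}.
\end{equation}

Fix $p\ne0$. We consider smooth periodic $h$ and, for $\chi_0$, also functions $h=p\vartheta+h_0$ on $(-\pi,\pi)$. After passing to a subsequence, $\chi(\cS^{t,s};h)$ and $\chi_0(\cS^{t,s};h)$ converge as $m\to\infty$, for all $t,s,h$. Let $\Lim$ denote the limit as $m\to\infty$, then $s\to\infty$, then $t\to\infty$. The last two limits exist by monotonicity. In particular, $\mu$ has a limit law $\mathbf P^\infty$. By \eqref{eq_sandwich},
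\begin{equation}\label{eq_invariance}
 \Lim\chi(F_*\cS^{t,s};h)=\Lim\chi(\cS^{t,s};h),\qquad F\in\Gamma,
\end{equation}
and the same holds for $\chi_0$.

\begin{proposition}\label{Prop_systems}
For smooth periodic $h$ we have $\Lim\chi_0(\cS^{t,s};h)=\exp(-\|h\|^2/2\alpha)$. For $h=p\vartheta+h_0$ this limit is zero.
\end{proposition}

\subsection{Loop equations}

We have $\cE(F_*\mu)=\cE(\mu)-B_F(\mu)$, where
\[
 B_F(\mu)=\iint\ln\left|\frac{e^{\i F(\theta)}-e^{\i F(\theta')}}{e^{\i\theta}-e^{\i\theta'}}\right|d\mu\,d\mu
\]
has a smooth kernel. If $F$ is smoothly close to the identity, then $e^{\alpha B_F}$ is uniformly integrable by \eqref{eq_domination}. For such $F\in\Gamma$, identity \eqref{eq_invariance} becomes
\begin{equation}\label{eq_covariance}
 \mathbf E^\infty e^{\i\int h\circ F\,d\mu+\alpha B_F(\mu)}=\mathbf E^\infty e^{\i\int h\,d\mu}\cdot\mathbf E^\infty e^{\alpha B_F(\mu)}.
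\end{equation}
In particular, $\mathbf P^\infty$ is rotation invariant.

Differentiate \eqref{eq_covariance} at time zero along the flows of $\cos l\theta$ and $\sin l\theta$, $l\ge1$, and combine the results into the complex vector field $e^{\i l\theta}$. The derivative of $\mu_k$ is $\i k\mu_{k+l}$. The derivative of $B_F$ is
\[
 \frac12\iint(e^{\i l\theta}-e^{\i l\theta'})\cot\frac{\theta-\theta'}2\,d\mu\,d\mu=\i\Bigl(\mu_0\mu_l+\sum_{j=1}^{l-1}\mu_j\mu_{l-j}\Bigr),
\]
which has mean zero by rotation invariance. We can differentiate the resulting identity in $h$. Since $\hat h_0$ is arbitrary, we can also fix the value of the integer $\mu_0$. Thus, for any polynomial $G$ in the variables $\mu_k$, $k\ne0$, and conditionally on any value of $\mu_0$ of positive probability,
\begin{equation}\label{eq_loop}
 \mathbf E^\infty\Bigl[\sum_{k\ne0}k\mu_{k+l}\frac{\partial G}{\partial\mu_k}+\alpha\Bigl(\mu_0\mu_l+\sum_{j=1}^{l-1}\mu_j\mu_{l-j}\Bigr)G\Bigm|\mu_0\Bigr]=0 .
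\end{equation}

\begin{lemma}\label{Lemma_unique}
If $\mathbf P^\infty(\mu_0=1)>0$, then under $\mathbf P_1^\infty$ the variables $\mu_k$, $k\ge1$, are independent centered complex Gaussians with $\mathbf E_1^\infty|\mu_k|^2=k/\alpha$.
\end{lemma}

\begin{proof}
The Gaussian law satisfies \eqref{eq_loop} with $\mu_0=1$. Indeed, apply the integration by parts formula $\alpha\mathbf E[\mu_jG]=|j|\,\mathbf E[\partial G/\partial\mu_{-j}]$. The terms with $-l\le k\le-1$ cancel the terms containing $\alpha$. For $k\ge1$, the terms with indices $k$ and $-k-l$ cancel each other.

It remains to show that \eqref{eq_loop} determines all moments. For partitions $\tau,\tau'$, let $\mathsf m(\tau,\tau')$ be the expectation of $\prod_i\mu_{\tau_i}\prod_i\mu_{-\tau'_i}$. We use induction on $|\tau'|$. Fix $\tau'$ and the size $|\tau|\ge1$. Apply \eqref{eq_loop} with $l=\tau_1$, and with $G$ equal to the product of the remaining factors. The terms with $k<0$ have smaller $|\tau'|$ and are known. The other terms give a square linear system for the numbers $\mathsf m(\tau,\tau')$, with matrix $\alpha(1+\mathsf C)+\mathsf J$. Here $\mathsf C$ cuts a part of $\tau$ in two and $\mathsf J$ joins two parts. Both matrices have integer entries, and $\mathsf C$ is nilpotent. The determinant is therefore a monic integer polynomial in $\alpha$, and it does not vanish because $\alpha$ is transcendental. Finally, $\mathsf m(\varnothing,\tau')$ is the complex conjugate of $\mathsf m(\tau',\varnothing)$, which was determined at the first step.
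\end{proof}

\subsection{Adding a charge}

The next lemma is where the condition $\alpha<1$ enters.

\begin{lemma}\label{Lemma_charge}
We have $\mathbf P^\infty(\mu_0=1)>0$. Moreover, $\mathbf P_0^\infty$--almost surely,
\begin{equation}\label{eq_LLN}
 \lim_{R\to\infty}\frac1R\sum_{k=1}^R\frac{\alpha|\mu_k|^2}k=1 .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $t,s$ and large $m$, the system contains $m'\ge m/2$ of the bumps $\nu_v$. We extend $Q$ to the list in which the missing $\nu_v$ are also present, and denote its bilinear form by $Q(\cdot,\cdot)$. Let $\delta_v$ be the basis vector of $\nu_v$. By Lemma \ref{Lemma_lattice}(4), for every real vector $x$,
\begin{equation}\label{eq_domination2}
 \mathbf E_0e^{2Q(z,x)}\le e^{Q(x)}.
\end{equation}
Let $Z_j$ be the sum of $e^{-Q(z)}$ over $\{\mu_0=j\}$. Then \eqref{eq_domination2} implies $Z_j\le Z_0$ for all $j$.

Take $z$ with law $\mathbf P_0$ and an independent index $U$, uniform among the $m'$ bumps which are present. The law of $z+\delta_U$ has density $(Z_1/Z_0)S$ with respect to $\mathbf P_1$, where
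\[
 S(z')=\frac1{m'}\sum_{v\text{ present}}e^{2Q(z',\delta_v)-Q(\delta_v)}.
\]
We claim that $S(z+\delta_U)$ is tight, uniformly in the system.

Condition on $U$. For $0\le j\le\lceil\log_2m\rceil$, let $V_j$ be the set of $v\in\Z_m$ with $|v-U|<2^j$. Let $x_j$ be the average of $\delta_v$ over $V_j$, and put $q_j=Q(x_j)$. The logarithmic kernel gives
\[
 q_j=\alpha\ln(m/2^j)+K/|V_j|+O(1),\qquad Q(\delta_v,x_j)=q_j+O(1)\quad(v\in V_j).
\]
Fix $\eta>0$ with $(1+\eta)(1+\alpha)<2$. For $b>0$, let $\Omega$ be the event that $2Q(z,x_j)\le b+\eta q_j$ for all $j$. Applying \eqref{eq_domination2} to $x=\eta x_j/2$, we get
\[
 \mathbf P_0(\Omega^c)\le\sum_je^{-\eta b/2-\eta^2q_j/4}\le Ce^{-\eta b/2}.
\]
For $v\in V_j$, applying \eqref{eq_domination2} to $x=\delta_v-x_j$, we get
\[
 \mathbf E_0\bigl[e^{2Q(z,\delta_v)-Q(\delta_v)};\Omega\bigr]\le e^{b+\eta q_j+Q(\delta_v-x_j)-Q(\delta_v)}\le Ce^{b-(1-\eta)q_j}.
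\]
The factor $e^{2Q(\delta_U,\delta_v)}$ is at most $C(m/2^j)^{2\alpha}$ for $v\in V_j\setminus V_{j-1}$, and at most $Cm^{2\alpha}e^{2K}$ for $v=U$. Therefore
\[
 \mathbf E_0[S(z+\delta_U);\Omega]\le Ce^b\Bigl(\sum_{j\ge1}(2^j/m)^{1-(1+\eta)\alpha}+m^{-1}(m^\alpha e^K)^{1+\eta}\Bigr)\le C'e^b .
\]
This proves the claim.

Consequently there is a function $o_T$, tending to zero as $T\to\infty$, such that for $0\le G\le1$,
\[
 \mathbf E_0G(\mu+\nu_U)\le T\,(Z_1/Z_0)\,\mathbf E_1G(\mu)+o_T .
\]
Taking $G=1$ bounds $Z_1/Z_0$ from below, which gives the first assertion. Taking continuous $G$ shows that any limit law of $\mu+\nu_U$ is absolutely continuous with respect to $\mathbf P_1^\infty$. By Lemma \ref{Lemma_unique}, \eqref{eq_LLN} holds $\mathbf P^\infty_1$--almost surely. It is unaffected by a bounded change of the coefficients $\mu_k$, so it also holds under $\mathbf P_0^\infty$.
\end{proof}

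\begin{proof}[Proof of Proposition \ref{Prop_systems}]
Take $\mu_0=0$, $l=1$ and $G=\mu_k\mu_{-k-1}$ in \eqref{eq_loop}. We find that $\mathbf E_0^\infty|\mu_k|^2/k$ does not depend on $k\ge1$. It is at least $1/\alpha$ by \eqref{eq_LLN} and Fatou's lemma, and at most $1/\alpha$ by \eqref{eq_domination}. By rotation invariance, $\int h\,d\mu$ has variance $\|h\|^2/\alpha$ for periodic $h$. By Lemma \ref{Lemma_lattice}(4), the function
\[
 t\mapsto e^{-t^2\|h\|^2/2\alpha}\,\mathbf E_0^\infty e^{t\int h\,d\mu}
\]
is a continuous limit of characteristic functions, hence is one itself. Its second derivative at zero vanishes, so it equals $1$ identically. This is the first assertion.

Now let $h=p\vartheta+h_0$, and let $F\in\Gamma$ belong to the flow of $\sin\theta$. This is a M\"obius map fixing $\pi$, and $B_F(\mu)=0$ when $\mu_0=0$. By \eqref{eq_invariance}, $\Lim\chi_0$ takes the same value at $h$ and at $h\circ F$. The difference $h\circ F-h$ is smooth and periodic, so Lemma \ref{Lemma_lattice}(2) gives
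\[
 \bigl(\Lim\chi_0(\cS^{t,s};h)\bigr)^4\le\exp\bigl(-\|h\circ F-h\|^2/2\alpha\bigr).
\]
We have $\|h_0\circ F\|=\|h_0\|$, and $F(\theta)-\theta=2\sum_{k\ge1}w^k\sin(k\theta)/k$, where $w$ can be arbitrarily close to $1$. So the right--hand side can be made arbitrarily small.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem_chain}}

We return to the parameters $\alpha,K$ of the theorem. Choose a transcendental $\alpha'\in(\alpha,\frac{1+\alpha}2)$. Put $m=\lceil\eps n/\ln n\rceil$ and $K'=\frac{1-\alpha'}2\ln m$. For large $n$ we have $m\ge n^{\gamma/2}$, and so $K'-K\ge c\ln n$. Consider $\cS^{t,s}$ with parameters $\alpha',K'$. Constants below may depend on $t$ and $\alpha'$.

By \eqref{eq_Mobius}, the support of each bump $\nu$ contains at least $c\ln n$ points $\Phi(t_j)$, and it meets boundedly many other supports. So we can choose distinct indices $j(\nu)$ with $\Phi(t_{j(\nu)})$ in the support of $\nu$. Then $t_{j(\nu)}\in I$. To $z$ with $\mu_0=0$ we associate $d\in\mathcal L$ by setting $d_{j(\nu)}=z_\nu$, and $d_j=0$ for the other $j$.

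Let $\tilde\nu$ be the image under $\Phi$ of the uniform measure on the arc of length $2\pi/n$ centered at $t_{j(\nu)}$. The energy of a measure of zero mass is M\"obius invariant. Smearing over these arcs multiplies $|\hat d_k|^2$ by $1-O(k^2/n^2)$. Hence
\[
 \cE_n(d)\le\cE\Bigl(\sum z_\nu\tilde\nu\Bigr)+C\sum z_\nu^2 .
\]
By \eqref{eq_Mobius}, each $\tilde\nu-\nu$ is supported on an arc of length $C/m$ and has density at most $m(\ln n)^C$. It has zero mass, so its energy is $O(\ln\ln n)$. Two such measures at distance $R/m$, $R\ge1$, have mutual energy $O(R^{-2})$. Thus $\cE(\sum z_\nu(\tilde\nu-\nu))\le C\ln\ln n\sum z_\nu^2$. By the triangle inequality, for large $n$,
\[
 A(d)\le\alpha'\cE(\mu)+K'\sum z_\nu^2 .
\]

By Lemma \ref{Lemma_lattice}(3), $\chi_n(h_n)$ is at most the $\mathbf P_0$--expectation of $\exp(\i\sum z_\nu h_n(\Phi(t_{j(\nu)})))$. Replacing $h_n(\Phi(t_{j(\nu)}))$ by $\int h_nd\nu$ changes each of the $O(m)$ coefficients by $O(1/m)$. By Lemma \ref{Lemma_lattice}(4), this changes the sum by a variable of variance $O(1/m)$. By \eqref{eq_domination} we may also replace $h_n$ by $h$. Hence $\chi_n(h_n)\le\chi_0(\cS^{t,s};h)+o(1)$ for all $t,s$. Every subsequence has a further subsequence along which Proposition \ref{Prop_systems} applies. Letting $\alpha'\downarrow\alpha$ completes the proof. \qed

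\section{Reduction of the lattice gas to the chain}\label{Section_reduction}

Let $\rho$ be subcritical. We work in one of two settings:
\begin{enumerate}
\item[(a)] $M^{\gamma-1}\le\eps\to0$, and $\varrho_M(\theta)\to\rho$ as $M\to\infty$, $\theta\to0$;
\item[(b)] $\eps=\gamma=1$, $W=0$ and $N/M\to\rho$.
\end{enumerate}
Fix a real trigonometric polynomial $f$, and let $\Pp^f$ be the probability measure proportional to $e^{X(f)}\Pp$. All probabilities in this section refer to $\Pp^f$.

\begin{proposition}\label{Prop_lower}
Let $h(\vartheta)=P\vartheta+h_0(\vartheta)$, where $P\in\Z$ and $h_0$ is a real trigonometric polynomial. Then $\limsup|\E^f\exp(\i\sum_ih(\vartheta_i))|$ is at most $\exp(-\|h_0\|^2/\beta)$ if $P=0$, and is zero if $P\ne0$.
\end{proposition}

Since $\rho$ is subcritical, there are integers $0\le r'<r$ such that
\[
 \fe=r\rho-r'>0,\qquad\alpha_0=\beta\fe^2/2<1 .
\]
Indeed, for $\rho=p/q$ we can achieve $\fe=1/q$, and for irrational $\rho$ we can make $\fe$ arbitrarily small. Fix $\alpha\in(\alpha_0,1)$. We will choose a small constant $\delta<\gamma/8$, and then a large integer $J$. Put
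\[
 n=\lfloor M^{1-2\delta}\rfloor,\qquad L=M/n,\qquad\ell=M^\delta,\qquad D=\ln^3M .
\]
Then $\eps n\ge n^{\gamma/2}$ and $L\le\eps M$ for large $M$. Let $\lambda\to0$ so slowly that $\lambda\ge1/\ln M$, that $|\varrho_M-\rho|\le\lambda^2$ on $I$, and that $\eps/\lambda\to0$ in case (a). The length of $I$ satisfies $|I|\le C\eps/\lambda$.

We encode a configuration by its indicator $\sigma$. Its energy is
\[
 H(\sigma)=\frac12\sum_{x,y}V(x-y)\sigma_x\sigma_y+M\sum_xW(\theta_x)\sigma_x ,
\]
where $V(x)=-\beta\ln|2\sin(\pi x/M)|+u(|x|)$ for $x\ne0$, and $V(0)=0$.

\subsection{Rigidity}

Call $\sigma$ \emph{rigid} if the number of particles in every arc differs by at most $D$ from the integral of $\frac M{2\pi}\varrho_M$ over that arc.

\begin{lemma}\label{Lemma_rigid}
The configuration is rigid with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $\varphi(x)=(V*\sigma)(x)+MW(\theta_x)$. Moving a particle from $x$ to an empty site $y$ changes $H-X(f)$ by $\varphi(y)-\varphi(x)+O(\ln M)$, and this move is injective. A union bound shows that, with probability $1-o(1)$,
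\begin{equation}\label{eq_balance}
 \varphi(x)\le\varphi(y)+C\ln M\qquad\text{whenever }\sigma_x=1,\ \sigma_y=0 .
\end{equation}
The effective potential
\[
 \varphi_{\rm eq}(\theta)=W(\theta)-\beta\int\ln|e^{\i\theta}-e^{\i\theta'}|\,\varrho_M(\theta')\frac{d\theta'}{2\pi}
\]
is continuous. The first variation of the energy (cf.\ \cite{DS}) gives a constant $c$ such that $\varphi_{\rm eq}\ge c$ on the support of $1-\varrho_M$ and $\varphi_{\rm eq}\le c$ on the support of $\varrho_M$.

Smear each particle uniformly over the arc of length $2\pi/M$ around it, and subtract $\frac M{2\pi}\varrho_M\,d\theta$. Call the resulting signed measure $\mu$. Its potential $U(w)=-\int\ln|w-e^{\i\theta}|\,d\mu$ is continuous on the Riemann sphere and vanishes at $0$. For $|\theta-\theta_x|\le\pi/M$,
\[
 \varphi(x)=M\varphi_{\rm eq}(\theta)+\beta U(e^{\i\theta})+O(\ln M).
\]
By the maximum principle, $U$ attains its maximum on the support of the positive part of $\mu$. Such a point lies in the arc of a particle and in the support of $1-\varrho_M$. So some particle $x$ has $\varphi(x)\ge Mc+\beta\max U-O(\ln M)$. Likewise some empty site $y$ has $\varphi(y)\le Mc+\beta\min U+O(\ln M)$. Now \eqref{eq_balance} gives $|U|\le C\ln M$.

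It follows that the conjugate function $\int\arg(1-we^{-\i\theta})\,d\mu$ is $O(\ln^2M)$ for $|w|=1-1/M$. Since the density of $\mu$ is $O(M)$, these values differ by $O(\ln M)$ from the boundary values. The difference of two boundary values is $\pm\pi$ times the $\mu$--mass of the arc between the two points.
\end{proof}

\subsection{Periodic patterns}

For $-M/2<x\le M/2$, let $\omega_x=1$ if the residue of $x$ modulo $r$ is less than $r'$, and $\omega_x=0$ otherwise. A \emph{cell} is a set of sites $\{jr,\dots,jr+r-1\}$ lying in $I$. It is \emph{plain} if $\sigma=\omega$ on it. A \emph{gap} is the run of plain cells between two consecutive non--plain cells. Its length is the number of cells in it, possibly zero.

\begin{lemma}\label{Lemma_patterns}
With probability $1-o(1)$, every arc of $\ell$ sites in $I$ contains a gap of length exactly $J$.
\end{lemma}

\begin{proof}
Let $w$ be a large multiple of $r$, and call a union of $w/r$ consecutive cells a tile. A tile is \emph{mixed} if it has at least $(J+2)r$ particles and at least $(J+2)r$ empty sites. The particles of a mixed tile can be rearranged to exhibit a gap of length $J$.

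In a rigid configuration, the average number of particles in $D^2$ successive overlapping tiles is $\rho w+o(1)$. This number changes by at most $r$ from one tile to the next. So one of these tiles is mixed, provided $w$ is large. Hence, for any arc of $\ell$ sites, one of its $w/r$ subdivisions into disjoint tiles (up to end effects) contains at least $\ell/D^3$ mixed tiles.

Fix an arc and a subdivision. Condition on the number of particles in each tile and on the configuration outside the tiles. Suppose that these data are compatible with a rigid configuration and that there are at least $\ell/D^3$ mixed tiles. Then all compatible configurations are rigid with $2D$ in place of $D$.

In such a configuration, moving one particle within its tile changes $H-X(f)$ by $O(\ln D)$. Indeed, $\varphi_{\rm eq}$ is constant on $I$, so we only need the contribution of the difference between $\sigma$ and the equilibrium density. Distances up to $D$ contribute $O(\ln D)$. Larger distances contribute $O(1)$, by summation by parts. So each mixed tile exhibits the required gap with probability at least $D^{-C}$, conditionally on all other tiles. The probability that none does is at most $\exp(-\ell D^{-C-3})$. A union bound finishes the proof.
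\end{proof}

\subsection{Conditioning}

Given $\sigma$, \emph{mark} the gaps independently, a gap of length $\xi$ with probability $M^{-\delta(\xi-J)^2}\mathbf 1_{\xi\le2J}$. Gaps of length $J$ are always marked. We require $\delta J^2>8$. Then, with probability $1-o(1)$, all marked gaps satisfy $|\xi-J|\le J/2$.

Let $\mathfrak D_0$ consist of the following data: the configuration outside the cells, the ordered list of contents of the non--plain cells, the positions of the first and last of them, the set of marked gaps, and the lengths of the unmarked gaps. Only the lengths of the marked gaps remain random.

Suppose that two rigid configurations are compatible with $\mathfrak D_0$, and that a non--plain cell is displaced by $g$ cells between them. The number of particles to its left changes by $r'g$, while the equilibrium mass changes by $(r\rho+o(1))g$. Since $\fe>0$,
\begin{equation}\label{eq_displacement}
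 |g|\le CD .
\end{equation}

By Lemmas \ref{Lemma_rigid} and \ref{Lemma_patterns}, with probability $1-o(1)$ some rigid configuration compatible with $\mathfrak D_0$ has a marked gap within $\ell$ sites of each point $t_j\in I$. Select one such gap for each $t_j\in I$, by a rule depending only on $\mathfrak D_0$, and call these gaps \emph{active}. Let $\mathfrak D$ consist of $\mathfrak D_0$ and the lengths of the other marked gaps. With probability $1-o(1)$ there is a rigid configuration $\sigma^0$ compatible with $\mathfrak D$, and we choose it as a function of $\mathfrak D$. By \eqref{eq_displacement}, its active gaps lie within $2\ell$ sites of the points $t_j$.

Write the active lengths as $\xi_j=\xi_j^0+d_j$, where $\xi^0_j$ are the lengths in $\sigma^0$. Given $\mathfrak D$, the vector $d$ ranges over
\[
 \cB=\{d\in\mathcal L:|\xi_j-J|\le J\text{ for all active gaps}\},
\]
with weight
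\begin{equation}\label{eq_conditional}
 e^{-H(\sigma)+X(f)}\prod_jM^{-\delta(\xi_j-J)^2}.
\end{equation}
Define $\cB'$ like $\cB$, with the bound $J/2$ in place of $J$. Then $d\in\cB'$ with probability $1-o(1)$.

Cut $\sigma^0$ at the active gaps and at the points $t_j\notin I$. This gives $n$ \emph{blocks} of length $L+O(\ell)$, where block $a$ runs from about $t_a$ to about $t_{a+1}$. Let $\Xi_a$ be the restriction of $\sigma^0-\omega$ to block $a$. Let $g_a=\sum_{j\le a}d_j$, the sum starting at the left end of $I$. Only blocks with $t_a,t_{a+1}\in I$ move, and they move by multiples of the period of $\omega$. Hence
\begin{equation}\label{eq_blocks}
 \sigma=\omega+\sum_a\Xi_a(\cdot-rg_a).
\end{equation}

\subsection{A mixture of discrete Gaussians}

Call a function a \emph{Laplace transform} if on its domain it equals $\int e^{\langle\zeta,y\rangle}\mathsf p(d\zeta)$ for a positive measure $\mathsf p$. Products of Laplace transforms are Laplace transforms. So is the exponential of a linear form, or of a nonnegative quadratic form.

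\begin{lemma}\label{Lemma_Laplace}
\begin{enumerate}
\item If $G$ has second differences at most $B$ on a finite interval of integers, then $\exp(-G(y)+(B/2+2)y^2)$ is a Laplace transform.
\item Let $G(y)=\sum_kc_ky^k$ be a real polynomial of bounded degree with $|c_k|\le M^{-\delta}\tau^{-k}$. On $|y|\le\tau$, the function $\exp(-G(y)+y^2/2\tau^2)$ is a Laplace transform up to a factor $1+O(M^{-10})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call the function $v$. The second differences of $\ln v$ are at least $4$. So for each point $j$ there is an exponential $v_j$ with $v_j(j)=v(j)$ and $v_j(y)\le e^{-2(y-j)^2}v(y)$. The matrix $(v_j(y)/v(y))_{y,j}$ has unit diagonal, and its off--diagonal row sums are less than $1/3$. By the Neumann series, the equations $\sum_jb_jv_j=v$ have a solution with $|b_j-1|\le1/2$.

(2) Take $\tau=1$ by scaling. On $[-1,1]$, the function $e^{-G}$ agrees up to $O(M^{-10})$ with a polynomial $G_1$ of bounded degree such that $G_1-1$ has coefficients $O(M^{-\delta})$. Let $\mathsf z$ be a standard Gaussian variable, and put $G_2(s)=\E G_1(s+\i\mathsf z)$. Then $G_1(y)=\E G_2(y+\mathsf z)$, and $G_2>0$ on $|s|\le\ln M$. Discarding the values $|y+\mathsf z|>\ln M$ gives
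\[
 e^{-G(y)}=e^{-y^2/2}\int_{-\ln M}^{\ln M}e^{sy}G_2(s)\,\frac{e^{-s^2/2}}{\sqrt{2\pi}}\,ds+O(M^{-10}).\qedhere
\]
\end{proof}

\begin{lemma}\label{Lemma_mixture}
There is $C_0\ge1$, independent of $\delta$ and $J$, with the following property. Let $A$ be given by \eqref{eq_A} with $K=C_0\delta\ln M$. On $\cB$, the weight \eqref{eq_conditional} equals $e^{-A(d)}$ times a Laplace transform, up to a factor $1+O(M^{-7})$.
\end{lemma}

\begin{proof}
Put $\mathcal K(s)=(\pi/n)^2/\sin^2(\pi s/n)$ and $\cD=\sum_{a<b}\mathcal K(a-b)(g_a-g_b)^2$. We use the identity $\sum_{s=1}^{n-1}\sin^2(\pi ks/n)/\sin^2(\pi s/n)=k(n-k)$, which gives
\begin{equation}\label{eq_Dirichlet}
 \cD=\sum_{k=1}^{n-1}\frac{\pi^2k(n-k)}{2n^3\sin^2(\pi k/n)}|\hat d_k|^2\le\cE_n(d)+C\sum_jd_j^2 .
\end{equation}
In case (a) we also have
\begin{equation}\label{eq_Poincare}
 \sum_ag_a^2\le C|I|\,n\,\cD ,
\end{equation}
as one sees by keeping in $\cD$ only the pairs in which one block does not move.

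By \eqref{eq_blocks}, $H-X(f)$ is a constant plus terms of five kinds, each a function of one integer variable $y$. We say that a term \emph{has coefficients} $c_k$ if on $\cB$ it equals $\sum c_ky^k+O(M^{-10})$, for a polynomial of bounded degree. The coefficients $c_0$ and $c_1$ play no role. Recall that $|d_j|\le2J$ on $\cB$.

\emph{Adjacent blocks.} The interaction across the $j$th active gap is a function of $y=d_j$. The second differences of $V$ with step $r$ are $O(|x|^{-2})$. So this function has second differences at most $C\ln L$, with $C$ independent of $\delta$ and $J$. We apply Lemma \ref{Lemma_Laplace}(1).

\emph{Distant blocks.} Let $a,b$ be at cyclic distance $s\ge2$. Their interaction is
\[
 \sum_{x,x'}\Xi_a(x)\Xi_b(x')V(x'-x+ry),\qquad y=g_b-g_a,\quad|y|\le2Js .
\]
The $k$th derivative of $V$ is $O((Ls)^{-k})$ here. By Taylor's formula, this term has coefficients $c_k=O(L^{2-k}s^{-k})$. We apply Lemma \ref{Lemma_Laplace}(2), with $\tau=s\ln M$, to the part of degree at least three. With $S_a=\sum_x\Xi_a(x)$, the quadratic coefficient is
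\[
 c_2=\frac{\beta r^2S_aS_b}{2L^2}\,\mathcal K(s)+O(s^{-3}).
\]
By rigidity, $S_a=(\fe/r+o(1))L$. This holds for all blocks in case (b), and for the blocks within distance $|I|^{1/2}$ of $\theta=0$ in case (a). The pairs involving a more remote block contribute $O(|I|^{-1/2}n^{-1}\sum g_a^2)$, which is $o(\cD)$ by \eqref{eq_Poincare}. The errors $O(s^{-3})$ are small compared to $\mathcal K(s)$ for large $s$. For bounded $s$ they contribute $O(\sum d_j^2)$. So, for every $\eta>0$ and large $M$,
\[
 \sum_{a,b}c_2y^2\le(\alpha_0+\eta)\cD+C_\eta\sum_jd_j^2 ,\qquad\sum_{a,b}y^2/\tau^2=o(\cD),
\]
where the sums run over unordered distant pairs.

\emph{The background.} Let block $a$ move, and let $s$ be its distance to the block at $\theta=\pi$. Its interaction with $\omega$ is $\sum_x\Xi_a(x)(V*\omega)(x+ry)$, where $y=g_a$ and $|y|\le CJs$. The function $\omega(\cdot+r)-\omega$ has zero sum and is supported within $r$ sites of $\theta=\pi$. So the increment of this term from $y$ to $y+1$ is a smooth function of $y$, with Taylor coefficients $O(L(Ls)^{-k-1})$. Summing over $y$, the term itself has coefficients $c_k=O(L^{1-k}s^{-k})$. We apply Lemma \ref{Lemma_Laplace}(2), with $\tau=s\ln M$, to the part of degree at least two. Again $\sum y^2/\tau^2=o(\cD)$.

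\emph{The potential.} This term occurs only in case (a). With $y=g_a$, it has coefficients $c_k=O(L^{2-k}n^{1-k})$. We split its part of degree at least three into $n$ equal summands, and apply Lemma \ref{Lemma_Laplace}(2) to each with $\tau=n\ln M$. All resulting quadratic forms, including $c_2y^2$, add up to $O(n^{-1}\sum g_a^2)$. This is $o(\cD)$ by \eqref{eq_Poincare}.

\emph{The tilt.} The $k$th derivative of $f\circ\Phi$ is $O(\eps^{-k})$. With $y=g_a$, this term has coefficients $c_k=O(L(\eps M)^{-k})$. There are $O(\eps n\ln M)$ active gaps, so $|y|=O(\eps n\ln M)$. We apply Lemma \ref{Lemma_Laplace}(2), with $\tau=\eps n\ln^2M$, to the part of degree at least two. The Cauchy--Schwarz inequality gives $\sum_ag_a^2/\tau^2\le\sum d_j^2$.

We have used $O(n^2)$ approximations. Including the marking factors, we have written \eqref{eq_conditional} as $(1+O(M^{-7}))e^{-A_1(d)}$ times a Laplace transform, where $A_1$ is a quadratic form with
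\[
 A_1(d)\le(\alpha_0+2\eta)\cD+(C\delta\ln M+C_\eta')\sum_jd_j^2 .
\]
Take $2\eta=\alpha-\alpha_0$. By \eqref{eq_Dirichlet}, $A_1\le A$ for a suitable $C_0$ and all large $M$. Then $e^{A-A_1}$ is a Laplace transform, and the lemma follows.
\end{proof}

We now fix $\delta$ so small that $K$ satisfies the hypothesis of Theorem \ref{Theorem_chain}, with $\gamma/2$ in place of $\gamma$. Let $\mathbf Q_\zeta$ be the probability measure on $\mathcal L$ proportional to $e^{-A(d)+\langle\zeta,d\rangle}$. By Lemma \ref{Lemma_mixture}, after changing the law of the model by $o(1)$ in total variation, we can introduce a random vector $\zeta$ such that, given $(\mathfrak D,\zeta)$, the law of $d$ is $\mathbf Q_\zeta(\,\cdot\mid\cB)$. With probability $1-o(1)$ we have $\mathbf Q_\zeta(\cB'\mid\cB)\ge1/2$. The next lemma removes the restriction to $\cB$.

\begin{lemma}\label{Lemma_box}
If $J$ is large enough and $\mathbf Q_\zeta(\cB'\mid\cB)\ge1/2$, then $\mathbf Q_\zeta(\cB)\ge1-1/M$.
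\end{lemma}

\begin{proof}
Write $A(d)=\langle d,(K+\mathsf G)d\rangle$, where $\mathsf G$ has Fourier multiplier $\alpha n/2|k|$. Let $\mathcal O$ be the set of those $d\in\mathcal L$ for which the oscillation of $2(K+\mathsf G)d-\zeta$ over $\{j:t_j\in I\}$ is at most $C_1\ln M$.

The value of $A$ on a difference of two basis vectors is $O(\ln M)$. So we can choose $C_1$, independently of $\delta$ and $J$, such that for $d\notin\mathcal O$ some transfer of a unit charge between two sites multiplies the weight by at least $M^3$. There are at most $M^2$ transfers, each is injective, and each maps $\cB'$ into $\cB$. Hence
\[
 \mathbf Q_\zeta(\mathcal O^c)\le1/M,\qquad\mathbf Q_\zeta(\mathcal O^c\cap\cB')\le\mathbf Q_\zeta(\cB)/M .
\]
In particular, there is a point $d\in\mathcal O\cap\cB'$.

Let $d'\in\mathcal O$ and $v=d'-d\ne0$. The oscillation of $Kv+\mathsf Gv$ over $I$ is at most $C_1\ln M$. The inverse of $\mathsf G$ has a multiplier proportional to $|k|$. The nonconstant Fourier coefficients of the function $|\theta|$ on $[-\pi,\pi]$ are nonpositive, and the first is negative. So $-\mathsf G^{-1}$ generates an irreducible random walk on $\Z_n$. By the maximum principle, $\mathsf Gv$ attains its maximum at a point where $v>0$, and its minimum at a point where $v<0$. Both points lie in $I$, so $\osc\mathsf Gv\le C_1\ln M$. Since $v$ has zero sum,
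\[
 \max_j|v_j|\le2C_1\ln M/K\le2C_1/\delta .
\]
If $J\ge4C_1/\delta$, then $d'\in\cB$. Thus $\mathcal O\subset\cB$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_lower}}

Define $h_n$, up to a constant, by
\[
 h_n'(\vartheta)=\bigl(r\varrho_M(\Phi^{-1}(\vartheta))-r'\bigr)h'(\vartheta),\qquad|\vartheta|\le\pi-\lambda .
\]
Extend it so that $h_n-\fe h$ is periodic, and linear on the remaining arc. By the choice of $\lambda$, the Lipschitz constant of $h_n-\fe h$ is $O(\lambda)$.

Suppose that $\sigma$ is rigid, so that $|g_a|\le CD$ by \eqref{eq_displacement}. The first two derivatives of $h\circ\Phi$ are $O(\Phi')$ and $O(\Phi'/\eps)$. Since $L\le\eps M$, the function $\Phi'$ varies by a bounded factor over a block. We use Taylor's formula, and then summation by parts together with the rigidity of $\sigma^0$. This shows that the displacement of block $a$ changes $\sum_ih(\vartheta_i)$ by
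\[
 g_a\bigl(h_n(\Phi(t_{a+1}))-h_n(\Phi(t_a))\bigr)+O\bigl(D\ell\,\Phi'(t_a)/M\bigr).
\]
The errors add up to $O(D\ell/L)=o(1)$. Summing by parts in $a$, we obtain
\[
 \sum_ih(\vartheta_i)=(\text{a function of }\mathfrak D)-\sum_jd_jh_n(\Phi(t_j))+o(1).
\]
Condition on $(\mathfrak D,\zeta)$, and apply Lemma \ref{Lemma_box} and then Lemma \ref{Lemma_lattice}(1). This gives
\[
 \Bigl|\E^f\exp\Bigl(\i\sum_ih(\vartheta_i)\Bigr)\Bigr|\le\chi_n(h_n)+o(1).
\]
We apply Theorem \ref{Theorem_chain} to the function $\fe h$, for which $p=\fe P$. If $P\ne0$, the right--hand side tends to zero. If $P=0$, its upper limit is at most $\exp(-\fe^2\|h_0\|^2/2\alpha)$. Finally, let $\alpha\downarrow\alpha_0=\beta\fe^2/2$. \qed

\section{Central limit theorem}\label{Section_proofs}

\begin{proposition}\label{Prop_CLT}
In either setting of Section \ref{Section_reduction}, let $f_M\to f$ in $C^1$. Then $X(f_M)$ converges, in distribution and in moments, to a centered Gaussian variable of variance $\frac2\beta\|f\|^2$.
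\end{proposition}

\begin{proof}
By Proposition \ref{Prop_subgaussian}, the variables $X(f_M)$ are uniformly sub--Gaussian. Applied to a rescaled function, the same proposition gives $\Var X(f)\le C\sup|f'|^2$. So we may assume that $f_M=f$ is a trigonometric polynomial.

Pass to a subsequence along which the linear statistics of all trigonometric polynomials converge jointly. Proposition \ref{Prop_lower} with $P\ne0$ and zero tilt gives \eqref{eq_uniform}. By Proposition \ref{Prop_upper}, $\frac{d^2}{dt^2}\Lambda(tf)\le\frac2\beta\|f\|^2$.

On the other hand, this second derivative is the variance of the limit law of $X(f)$ under $\Pp^{tf}$. By Proposition \ref{Prop_lower} with $P=0$, the characteristic function of that law at $s$ has modulus at most $\exp(-s^2\|f\|^2/\beta)$. So the variance is at least $\frac2\beta\|f\|^2$. Since $X(f)$ is centered, $\Lambda(tf)=t^2\|f\|^2/\beta$ for all $t$. The limit is thus the same along all subsequences.
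\end{proof}

\begin{proof}[Proof of Theorems \ref{Theorem_global} and \ref{Theorem_meso}]
Theorem \ref{Theorem_global} is Proposition \ref{Prop_CLT} in setting (b). For Theorem \ref{Theorem_meso}, take $\eps=\pi R/M$ in setting (a). Then $g(x_i/R)=f_M(\vartheta_i)$, where
\[
 f_M(\vartheta)=g\bigl(\eps^{-1}\arctan(\eps\tan(\vartheta/2))\bigr)\longrightarrow f(\vartheta)=g(\tan(\vartheta/2))
\]
in $C^1$. The substitution $x=\tan(\vartheta/2)$ in the formula
\[
 \|f\|^2=\frac1{4\pi^2}\iint\frac{(f(\vartheta)-f(\vartheta'))^2}{4\sin^2\frac{\vartheta-\vartheta'}2}\,d\vartheta\,d\vartheta'
\]
gives the stated variance.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary_number}]
Let $S(k)=\E|\sum_ie^{\i k\theta_{x_i}}|^2$ for $1\le k<M$, and $T(x)=\sum_{1\le k\le x}S(k)$. With $w=\frac{1-\eps}{1+\eps}$ we have $e^{\i\Phi(\theta)}=\frac{e^{\i\theta}-w}{1-we^{\i\theta}}$. Rotation invariance therefore gives
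\[
 \E|X(e^{\i\vartheta})|^2=\frac{(1-w^2)^2}{(1-w^M)^2}\sum_{k=1}^{M-1}w^{2k-2}S(k).
\]
The left--hand side is bounded for all $\eps$ by Proposition \ref{Prop_subgaussian}. Hence $T(x)\le Cx^2$ for $x\le M/2$. For any $\delta>0$, it tends to $2/\beta$ when $M^{\delta-1}\le\eps\to0$, by Proposition \ref{Prop_CLT}. The continuity theorem for Laplace transforms, applied to the measures $x^{-2}\sum_kS(k)\delta_{k/x}$, then shows that $T(x)\sim x^2/\beta$ whenever $x\to\infty$ and $x\le M^{1-\delta}$.

Finally,
\[
 \Var\mathcal N_l=\sum_{k=1}^{M-1}S(k)\,\frac{\sin^2(\pi kl/M)}{M^2\sin^2(\pi k/M)}.
\]
For $k\le M/2$, the average of the numerator over $l\le R$ is both $O((kR/M)^2)$ and $\frac12+O(M/kR)$. Summing by parts and using $S(k)=S(M-k)$, we get, for $\delta<\gamma$,
\[
 \frac1R\sum_{l=1}^R\Var\mathcal N_l=\sum_{M/R\le k\le M^{1-\delta}}\frac{S(k)}{\pi^2k^2}+O(\delta\ln M)=\frac{2+o(1)}{\beta\pi^2}\ln R+O(\delta\ln M).
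\]
Since $\ln R\ge\gamma\ln M$ and $\delta$ is arbitrary, the result follows.
\end{proof}

\end{document}
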